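\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\def\C{\mathbb{C}}\def\Z{\mathbb{Z}}\def\Q{\mathbb{Q}}\def\F{\mathbb{F}}
\def\bv{\mathbf{v}}\def\bu{\mathbf{u}}\def\be{\mathbf{e}}\def\bw{\mathbf{w}}
\def\calZ{\mathcal{Z}}
\def\fb{\mathfrak{b}}\def\fn{\mathfrak{n}}\def\ft{\mathfrak{t}}
\DeclareMathOperator{\Rep}{Rep}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\prm}{par}

\begin{document}

\title[Integral forms and tree modules]{Indecomposable representations of quivers over the integers and tree modules}
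\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every positive root of a loop-free quiver, other than a proper multiple of an isotropic root, we prove that the general indecomposable representation does not depend on the characteristic. The varieties swept out by these representations are the fibres of one flat scheme over $\Z$, and the dimension of the endomorphism algebra is constant. For a real root there is a unique representation over $\Z$ that is indecomposable over every field, and over each field it is a tree module. We also prove Ringel's tree module conjecture for all roots of quivers with at most three vertices, of quivers with no simple edge, and of complete quivers.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Kac polynomials and indecomposable representations}
Let $\Gamma$ be a finite quiver without loops and let $\bv$ be a dimension vector. The Kac polynomial $A_{\Gamma,\bv}(q)$ counts the absolutely indecomposable representations of dimension $\bv$ over $\F_q$. It is non-zero exactly when $\bv$ is a positive root \cite{kac1,kac2,kac3}. For certain roots of supernova quivers, Gunnells, Letellier and Rodriguez Villegas \cite{GLV} explained this count by matrix normal forms. Their forms are the same over all fields, and $A_{\Gamma,\bv}$ becomes a sum over spanning trees.

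One would like both features, uniformity in the field and the presence of trees, for arbitrary roots. The difficulty lies with the roots that are not Schur roots. For these a general representation is decomposable, the indecomposables are in special position, and Kac's counting argument does not locate them.

\subsection{Independence of the characteristic}
Over an algebraically closed field $\kappa$, the indecomposables of dimension $\bv$ have a unique irreducible family with the largest number of parameters. Let $Z_\bv(\kappa)$ be its closure in the representation space. Let $e_\bv(\kappa)$ be the dimension of the endomorphism algebra of its general member. By uniqueness $Z_\bv(\C)$ is defined over $\Q$, and we write $\calZ_\bv$ for its closure in the representation space over $\Z$.

\begin{theorem}\label{main1}
Let $\bv$ be a positive root that is not a proper multiple of an isotropic root. For every algebraically closed field $\kappa$,
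$$
\calZ_\bv(\kappa)=Z_\bv(\kappa)\qquad\text{and}\qquad e_\bv(\kappa)=e_\bv(\C).
$$
\end{theorem}

For real roots we can say more. Given bases of a representation, its \emph{coefficient graph} has the basis vectors as vertices and one edge for each non-zero matrix entry. A \emph{tree module} is an absolutely indecomposable representation whose coefficient graph is a tree in some bases.

\begin{theorem}\label{main2}
Let $\bv$ be a positive real root.
\begin{enumerate}
\item There are dimension vectors $\bu_1,\dots,\bu_\ell$ such that, over every algebraically closed field, the general representation having a filtration with successive quotients of these dimensions is the indecomposable of dimension $\bv$.
\item Over every field, the absolutely indecomposable representation of dimension $\bv$ is a tree module.
\item Up to isomorphism there is exactly one representation $\Lambda$ by free $\Z$-modules of rank vector $\bv$ such that $\Lambda\otimes\kappa$ is indecomposable for every field $\kappa$. The groups $\End(\Lambda)$ and $\Ext^1(\Lambda,\Lambda)$ are free and commute with base change.
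\end{enumerate}
\end{theorem}

For real Schur roots, (2) is due to Ringel \cite{ringel-tree} and (3) to Crawley-Boevey \cite{CB-rigid}. For other real roots, Crawley-Boevey \cite{CB-moment} constructed the indecomposable in characteristic zero using deformed preprojective algebras. In arbitrary characteristic, constructions and formulas for the endomorphism algebra were given for certain quivers with two or three vertices by Ringel \cite{ringel-refl}, Jensen and Su \cite{JS} and Wiedemann \cite{wie1}. Wiedemann \cite{wie2} showed that the universal extension functors of \cite{ringel-refl} do not reach all real roots.

\subsection{Tree modules for imaginary roots}
Ringel \cite[Problem 9]{ringel-problems} asked whether every positive root is the dimension vector of a tree module, and conjectured that an imaginary root has more than one. Weist proved this for generalized Kronecker quivers \cite{weist-kron} (see also \cite{ringel-kron}), and for imaginary Schur roots and isotropic roots of acyclic quivers \cite{weist-tree}. Non-Schur roots of quivers with three vertices are studied in \cite{FW}. The relation with Kac polynomials is discussed in \cite{KW}.

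Write $n_{ij}$ for the number of arrows joining $i$ and $j$, in either direction.

\begin{theorem}\label{main3}
Assume one of the following:
\begin{enumerate}
\item[(a)] $n_{ij}\neq1$ for all $i,j$;
\item[(b)] $n_{ij}\geq1$ for all $i\ne j$;
\item[(c)] $\Gamma$ has at most three vertices.
\end{enumerate}
Then over every field each positive root is the dimension vector of a tree module, and each imaginary one of at least two non-isomorphic tree modules.
\end{theorem}

The same conclusion holds on the whole Weyl orbit of each fundamental supernova root of \cite{GLV} with at least two long legs (Proposition \ref{supernova}). We do not prove Ringel's conjecture for all imaginary roots. Our method for them uses cycles in the underlying graph, and gives nothing when that graph is a tree.

\section{Generalities on quivers}

\subsection{Roots}
Let $I$ and $\Omega$ be the sets of vertices and arrows of $\Gamma$, and let $h(\gamma)$, $t(\gamma)$ be the head and tail of $\gamma\in\Omega$. Put
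$$
\langle\bu,\bv\rangle=\sum_iu_iv_i-\sum_\gamma u_{t(\gamma)}v_{h(\gamma)},\qquad
(\bu,\bv)=\langle\bu,\bv\rangle+\langle\bv,\bu\rangle,
$$
and $d(\bv)=1-\langle\bv,\bv\rangle$. The Weyl group is generated by the reflections $s_i(\bv)=\bv-(\bv,\be_i)\be_i$. The real roots are the Weyl conjugates of the $\be_i$. A non-zero dimension vector is \emph{fundamental} if it has connected support and $(\bv,\be_i)\le0$ for all $i$. The positive imaginary roots are the Weyl conjugates of the fundamental vectors.

We call $\lambda\in\Z^I$ \emph{generic} for $\bv$ if, among the vectors $0\le\bu\le\bv$, the equation $\lambda\cdot\bu=0$ holds exactly for those proportional to $\bv$. Such a $\lambda$ always exists.

\subsection{Representations}
Let $\kappa$ be algebraically closed. The group $G=\prod_i\GL_{v_i}$ acts on the space $\Rep_\bv$ of representations of dimension $\bv$. The stabilizer $\Aut(x)$ of a point is open in $\End(x)$, hence connected. For an irreducible $G$-stable closed subset $Z$, let $e(Z)$ be the general value of $\dim\End$ on $Z$. Its number of parameters is
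$$
\prm(Z)=\dim Z-\dim G+e(Z).
$$

\begin{theorem}[Kac \cite{kac1,kac2}]\label{kac}
There is an indecomposable of dimension $\bv$ if and only if $\bv$ is a positive root, and it is unique when $\bv$ is real. If the general member of $Z$ is indecomposable, then $\prm(Z)\le d(\bv)$. For a positive root, equality holds for exactly one such $Z$.
\end{theorem}

This $Z$ is $Z_\bv(\kappa)$. Its formation commutes with extension of algebraically closed fields.

\subsection{The dual of Ext}
For representations $X,Y$, the spaces $\Hom(Y,X)$ and $\Ext(Y,X)=\Ext^1(Y,X)$ are the kernel and cokernel of
\begin{equation}\label{delta}
\delta\colon\bigoplus_i\Hom(Y_i,X_i)\longrightarrow\bigoplus_\gamma\Hom(Y_{t(\gamma)},X_{h(\gamma)}),
\end{equation}
where $\delta(\varphi)_\gamma=\varphi Y_\gamma-X_\gamma\varphi$. Higher Ext groups vanish. We regard all maps as maps between the total spaces $\bigoplus_iX_i$ and $\bigoplus_iY_i$. The trace pairing identifies $\Ext(Y,X)^*$ with
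$$
N(X,Y)=\Big\{(\eta_\gamma\colon X_{h(\gamma)}\to Y_{t(\gamma)})_\gamma\ \Big|\ \sum_\gamma(Y_\gamma\eta_\gamma-\eta_\gamma X_\gamma)=0\Big\}.
$$
Composition with homomorphisms on $N$ is dual to push-out and pull-back on $\Ext$. We write all these operations as products.

\section{Reduction modulo a prime}

Indecomposability is neither an open nor a closed condition. We detect it by a rational semi-invariant, which can be specialized along a divisor.

Let $\bv$ be as in Theorem \ref{main1}. Fix $\lambda$ generic for $\bv$ and put $\theta(g)=\prod_i\det(g_i)^{\lambda_i}$.

\begin{lemma}\label{semi}
In characteristic zero there are an integer $n\ne0$ and a non-zero rational function $f$ on $Z=Z_\bv(\kappa)$ with $f(gz)=\theta(g)^nf(z)$.
\end{lemma}

\begin{proof}
An automorphism of an indecomposable has a single eigenvalue, so $\theta$ is trivial on the stabilizer of a general $z\in Z$. Let $G$ act on $Z\times\kappa^\times$ by $g(z,s)=(gz,\theta(g)s)$. For general $z$, the points $(z,s)$ lie in distinct orbits. Rational invariants separate general orbits (Rosenlicht \cite{ros}), so some rational invariant depends on $s$. Expand it as $\sum_mF_m(z)s^m$. Then $F_m(gz)=\theta(g)^{-m}F_m(z)$, and $F_m\ne0$ for some $m\ne0$.
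\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
It suffices to treat $\kappa=\overline\F_p$. Let $R$ be a complete discrete valuation ring of characteristic zero with residue field $\kappa$. After a finite extension, we may assume that the function $f$ of Lemma \ref{semi} is defined over its fraction field.

The scheme $\calZ=\calZ_\bv\otimes R$ is integral and flat over $R$. It contains the zero section, because $Z_\bv$ is a cone. So its special fibre is non-empty and of pure dimension $\dim Z_\bv(\C)$. Let $D$ be a component of this fibre. We must show that $D=Z_\bv(\kappa)$ and $e(D)=e_\bv(\C)$.

The normalization $\calZ'\to\calZ$ is finite, and the action of the smooth group scheme $G_R$ lifts to it. Choose a component $D'$ of the special fibre of $\calZ'$ mapping onto $D$. It is $G$-stable since $G$ is connected. Let $a>0$ and $b$ be the orders of $p$ and of $f$ along $D'$. Then $f^ap^{-b}$ is a unit at the generic point of $D'$. Its restriction $\bar f$ is a non-zero rational function on $D'$ satisfying
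$$
\bar f(gz)=\theta(g)^{an}\bar f(z).
$$
Let $z\in D'$ be a point where $\bar f$ is defined and non-zero, and let $x\in D$ be its image. The connected group $\Aut(x)$ acts on the finite fibre over $x$, so it fixes $z$. Hence $\theta^{an}$ is trivial on $\Aut(x)$. Applying this to the scalars acting on one direct summand, we see that every summand of $x$ has dimension vector proportional to $\bv$.

By semicontinuity on $\calZ$ we have $e(D)\ge e_\bv(\C)$, and therefore
\begin{equation}\label{parD}
\prm(D)=d(\bv)+e(D)-e_\bv(\C)\ge d(\bv).
\end{equation}
Suppose that the general member of $D$ has $k\ge2$ indecomposable summands. Their dimensions are $m_1\bu,\dots,m_k\bu$ with $\bu$ indivisible. Then $\bv$ is divisible, so $c=-\langle\bu,\bu\rangle\ge1$ by hypothesis. Theorem \ref{kac}, applied to each summand, gives
$$
\prm(D)\le k+c\sum_j m_j^2<1+c\Big(\sum_j m_j\Big)^2=d(\bv),
$$
contrary to \eqref{parD}. So the general member of $D$ is indecomposable. Now Theorem \ref{kac} forces equality in \eqref{parD} and gives $D=Z_\bv(\kappa)$.
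\end{proof}

\begin{corollary}
For $\bv$ as in Theorem \ref{main1}, there is a representation of rank vector $\bv$ over the ring $\overline\Z$ of algebraic integers all of whose specializations to fields are absolutely indecomposable.
\end{corollary}

\begin{proof}
Let $U\subset\calZ_\bv$ be the open set on which $\dim\End=e_\bv(\C)$. The endomorphism algebras form a vector bundle on $U$, and having a single eigenvalue is a closed condition. So all geometric points of $U$ are indecomposable. By Theorem \ref{main1}, $U$ maps onto $\operatorname{Spec}\Z$. An integral separated scheme of finite type that maps onto $\operatorname{Spec}\Z$ with geometrically irreducible generic fibre has a $\overline\Z$-point, by the theorem of Rumely and Moret-Bailly \cite{MB}.
\end{proof}

\section{Real roots}

\subsection{Echelon forms}\label{echelon}
Let $\bw=(\bu_1,\dots,\bu_\ell)$ be a sequence of dimension vectors with sum $\bv$. Let $L_\bw\subset\Rep_\bv$ be the space of representations preserving the standard flag with these successive quotients. Let $B\subset G$ be the upper triangular subgroup, $\fb$ the algebra of upper triangular matrices and $\fn$ its radical. The space $L_\bw$ is spanned by matrix units and is a $\fb$-bimodule.

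The proof below reduces one entry at a time, as in the algorithms of Kleiner--Roiter and Belitskii (see \cite{serg}). Completeness of the flag variety prevents a continuous parameter from appearing.

\begin{proposition}\label{forest}
Let $\kappa$ be algebraically closed, and let $O$ be a $G$-orbit such that $O\cap L_\bw$ is dense in $L_\bw$. Then $O\cap L_\bw$ contains a point with entries $0$ and $1$ whose coefficient graph is a forest.
\end{proposition}

\begin{proof}
Since $O$ is locally closed, $O\cap L_\bw$ is open in $L_\bw$. List the matrix units $E_1,\dots,E_N$ of $L_\bw$ so that the column index minus the row index is non-decreasing. Let $L^k$ be the span of the $E_j$ with $j>k$. Each $L^k$ is a $\fb$-bimodule, and $\fn L^k+L^k\fn\subset L^{k+1}$.

We construct $x^k=\sum_{j\le k}c_jE_j$, with $c_j\in\{0,1\}$, whose graph is a forest and which has the following two properties.
\begin{enumerate}
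\item[(i)] The set $Y^k=O\cap B\cdot(x^k+L^k)$ is non-empty and closed in $O$.
\item[(ii)] The algebra $\fb^k=\{b\in\fb\mid bx^k-x^kb\in L^k\}$ equals $\ft^k\oplus\fn^k$, where $\fn^k\subset\fn$ and $\ft^k$ consists of the diagonal matrices constant on each component of the forest.
\end{enumerate}
We start from $x^0=0$, and $x^N$ will be the required point.

Suppose $x^k$ is given. The stabilizer of $x^k+L^k$ in $B$ is the unit group $B^k$ of $\fb^k$. Its Lie algebra $\fb^k$ is the whole infinitesimal stabilizer, so
\begin{equation}\label{bundle}
B\cdot(x^k+L^k)\simeq B\times_{B^k}(x^k+L^k).
\end{equation}
Let $E_{k+1}$ send the basis vector $\alpha$ to the basis vector $\beta$. Define a linear form $\rho$ on $\fb^k$ by $bx^k-x^kb\equiv\rho(b)E_{k+1}$ modulo $L^{k+1}$. It vanishes on $\ft^k$. An element $b\in B^k$ acts on the coefficient $c$ of $E_{k+1}$ by
$$
c\longmapsto\big(b_{\beta\beta}\,c+\rho(b)\big)/b_{\alpha\alpha}.
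$$
There are three cases.

If $\rho\ne0$, this action is transitive. Take $c_{k+1}=0$. Then $Y^{k+1}=Y^k$ and $\fb^{k+1}=\ft^k\oplus(\fn^k\cap\ker\rho)$.

Suppose $\rho=0$ and $\alpha,\beta$ lie in different components. The orbits are $\{0\}$ and $\kappa^\times$. If $O$ meets $x^k+L^{k+1}$, take $c_{k+1}=0$. Then $\fb^{k+1}=\fb^k$, and $Y^{k+1}$ is closed in $Y^k$ by \eqref{bundle}. Otherwise take $c_{k+1}=1$. Then $Y^{k+1}=Y^k$, the new edge joins two components, and $\fb^{k+1}\subset\fb^k$ is cut out by $b_{\alpha\alpha}=b_{\beta\beta}$.

Finally suppose $\rho=0$ and $\alpha,\beta$ lie in the same component. By \eqref{bundle}, $c$ extends to a $B$-invariant regular function on $Y^k$. Fix $x\in O$. By (i), the function $g\mapsto c(gx)$ descends to a closed subvariety of the projective variety $B\backslash G$, so it takes finitely many values. But $O\cap(x^k+L^k)$ is non-empty and open in $x^k+L^k$, so $c$ takes infinitely many values on it. This case therefore does not occur.
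\end{proof}

\subsection{A canonical rigid subrepresentation}
Let $V$ be any representation over $\C$. Let $M\subset V$ be the largest subrepresentation killed by $\eta_\gamma$ for all $\eta\in N(V,V)$ and $\gamma\in\Omega$. Let $\varepsilon\in\Ext(W,M)$ be the class of
$$
0\longrightarrow M\overset{\iota}{\longrightarrow}V\overset{\pi}{\longrightarrow}W\longrightarrow0.
$$
By construction $N(V,V)=N(W,V)\pi$, and no non-zero subrepresentation of $W$ is killed by $N(W,V)$.

\begin{lemma}\label{key}
We have
\begin{enumerate}
\item $\Ext(M,M)=0$;
\item $\Ext(W,M)=\End(M)\,\varepsilon+\varepsilon\End(W)$;
\item $N(W,W)$ is spanned by $\End(W)\,\pi\,N(W,V)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\psi\in\Hom(V,W)$. For $\eta\in N(W,V)$ the element $\eta\psi$ lies in $N(V,V)$, so it kills $M$. Thus $\psi(M)$ is killed by $N(W,V)$ and must be zero. This shows that $\Hom(V,W)=\End(W)\pi$.

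The map $\Ext(V,M)\to\Ext(V,V)$ is zero, being dual to the restriction $N(V,V)\to N(M,V)$. The long exact sequence then gives
\begin{equation}\label{extVM}
\Ext(V,M)=\varepsilon\Hom(V,W)=\varepsilon\End(W)\pi.
\end{equation}
The restriction $\Ext(V,M)\to\Ext(M,M)$ is onto and $\pi\iota=0$, which proves (1). The kernel of $\Ext(W,M)\to\Ext(V,M)$ is $\End(M)\varepsilon$, which with \eqref{extVM} proves (2).

For (3), let $\zeta\in\Ext(W,W)$ be orthogonal to $\End(W)\pi N(W,V)$. This means that $\zeta\End(W)\pi=0$ in $\Ext(V,W)$. In particular $\zeta\pi=0$, so $\zeta=\varphi\varepsilon$ for some $\varphi\in\Hom(M,W)$. By \eqref{extVM} we get $\varphi\Ext(V,M)=0$, or dually $N(W,V)\varphi=0$. Hence $\varphi(M)=0$ and $\zeta=0$.
\end{proof}

Call $V$ \emph{triangular} if the operators $V_\gamma$ and $\eta_\gamma$, for $\gamma\in\Omega$ and $\eta\in N(V,V)$, generate a nilpotent algebra (without unit).

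\begin{proposition}\label{flag}
If $V$ is triangular, then its orbit meets some $L_\bw$ in a dense subset.
\end{proposition}

\begin{proof}
We argue by induction on $\dim V$, and may assume $V\ne0$. Some non-zero vector is killed by all the operators, so $M\ne0$.

We first check that $W$ is triangular. The space $\bar N=\pi N(W,V)$ consists of the operators induced on $W$ by $N(V,V)$. So all long words in the $W_\gamma$ and in the components of elements of $\bar N$ vanish. By Lemma \ref{key}(3), it remains to allow endomorphisms of $W$ between the letters. These commute with the $W_\gamma$, and $\bar N\End(W)\subset\bar N$. Each can therefore be moved to the left until it is absorbed or reaches the start of the word. Hence $W$ is triangular.

Let $\bw'$ be a sequence that works for $W$, and put $\bw=(\underline{\dim}\,M,\bw')$. By Lemma \ref{key}(1), $M$ has an open orbit. So the two diagonal blocks of a general point of $L_\bw$ are isomorphic to $M$ and $W$. By Lemma \ref{key}(2), the orbit of $\varepsilon$ under $\Aut(M)\times\Aut(W)$ is open in $\Ext(W,M)$. So a general point of $L_\bw$ is isomorphic to $V$.
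\end{proof}

\subsection{Real root representations are triangular}
We lift $V$ to a deformed preprojective algebra, following Crawley-Boevey \cite{CB-moment}, and use the rigidity of all multiples of the lift.

\begin{proposition}\label{triangular}
The indecomposable complex representation $V=(x_\gamma)$ of a positive real root $\bv$ is triangular.
\end{proposition}

\begin{proof}
Let $\lambda$ be generic for $\bv$, viewed as the operator acting by $\lambda_i$ on $V_i$. The map $y\mapsto\sum_\gamma[x_\gamma,y_\gamma]$ is the transpose of \eqref{delta}, so its image is the orthogonal of $\End(V)$. Every endomorphism is a scalar plus a nilpotent, so $\lambda$ lies in this image. Choose $y$ with
\begin{equation}\label{moment}
\sum_\gamma[x_\gamma,y_\gamma]=\lambda.
\end{equation}
A graded subspace of dimension $\bu$ stable under $x$ and $y$ has $\lambda\cdot\bu=0$, as one sees by taking traces. Since $\bv$ is indivisible, $(x,y)$ is simple.

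Put $N=N(V,V)$. The map $\varphi\mapsto[\varphi,y]$ sends $\End(V)$ to $N$, and its kernel is $\C$ by Schur's lemma. It is onto, because $\dim\End(V)-\dim N=\langle\bv,\bv\rangle=1$.

On $V\otimes\C^n$ the solutions of \eqref{moment} form the affine space $y\otimes1+N\otimes\Mat_n$. By the surjectivity just proved, the orbit of $y\otimes1$ under $\Aut(V\otimes\C^n)$ is dense in it. So the trace of any word in the $x_\gamma$ and $y_\gamma$ is constant on this affine space.

Let $\omega$ be a word with exactly $n\ge1$ letters of type $y$, and let $\eta\in N\otimes\Mat_n$. For $m\geq1$, the coefficient of $s^{nm}$ in $\tr\omega(x,y\otimes1+s\eta)^m$ is $\tr\omega(x,\eta)^m$, and it vanishes. So $\omega(x,\eta)$ is nilpotent. Now take
$$
\eta=\eta^1\otimes E_{12}+\eta^2\otimes E_{23}+\dots+\eta^n\otimes E_{n1},\qquad\eta^j\in N.
$$
Then $\omega(x,\eta)$ is block diagonal. Its first block is obtained from $\omega$ by using $\eta^j$ for the $j$-th letter of type $y$, and this block is nilpotent.

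Words in the $x_\gamma$ alone have trace zero as well, because $sx$ is indecomposable, hence isomorphic to $x$, for all $s\ne0$. So the trace vanishes on the algebra generated by all the $x_\gamma$ and $\eta_\gamma$, and this algebra is nilpotent.
\end{proof}

\subsection{Proof of Theorem \ref{main2}}
(1) By Propositions \ref{triangular} and \ref{flag} there is a $\bw$ for which the general point of $L_\bw(\C)$ is the indecomposable. The map $G\times_BL_\bw\to\Rep_\bv$ is proper over $\Z$ and has integral source, so its image is $\calZ_\bv$. By Theorem \ref{main1},
$$
Z_\bv(\kappa)=G(\kappa)\cdot L_\bw(\kappa)
$$
for every algebraically closed $\kappa$. The indecomposable orbit is open in $Z_\bv(\kappa)$, so it meets $L_\bw(\kappa)$ in a non-empty open set.

(2) For $p$ zero or prime, Proposition \ref{forest} gives a point $T_p\in L_\bw(\Z)$ with entries $0$ and $1$ that is absolutely indecomposable in characteristic $p$. Its graph is a forest, and is connected by indecomposability. Over any field of characteristic $p$, an absolutely indecomposable representation of dimension $\bv$ is isomorphic to $T_p$, by Theorem \ref{kac} and the Noether--Deuring theorem.

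(3) Put $e=e_\bv(\C)$. By (1) and Theorem \ref{main1}, every point of $L_\bw(\kappa)$ has $\dim\End\ge e$, with equality exactly when it is indecomposable. By semicontinuity, $T_0$ is absolutely indecomposable modulo all primes outside a finite set $S$, and $T_p\otimes\Q\simeq T_0\otimes\Q$ for every $p$. Fix such isomorphisms for $p\in S$. Let $\Lambda\subset T_0\otimes\Q$ be the lattice that agrees locally with $T_p$ at each $p\in S$ and with $T_0$ elsewhere. It is stable under the arrows, and $\Lambda\otimes\kappa$ is indecomposable for every field $\kappa$.

Let $\Lambda'$ be any representation with this property. The map \eqref{delta} for $\Lambda$ and $\Lambda'$ has the same rank over all fields. So its kernel and cokernel are free and commute with base change. Consider the integral form $\varphi\mapsto\prod_i\det\varphi_i$ on $\Hom(\Lambda,\Lambda')$. Over $\overline\Q$ it vanishes exactly on the hyperplane of non-isomorphisms. It is therefore $c$ times a power of a primitive linear form $l$, with $c\in\Z$. The two representations are isomorphic modulo every prime, so $c=\pm1$. Any $\varphi$ with $l(\varphi)=1$ is then an isomorphism. \qed

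\section{Imaginary roots}

\subsection{The universal cover}
We may assume that $\Gamma$ is connected. Its universal cover $\tilde\Gamma$ is a tree, on which the free group $\pi_1(\Gamma)$ acts freely. The push-down of a finite-dimensional indecomposable representation of $\tilde\Gamma$ is indecomposable. Two indecomposables have isomorphic push-downs only if they are translates \cite[Lemma 3.5]{gab}. Push-down does not change coefficient graphs.

Covers were used to construct tree modules in \cite{weist-kron,ringel-kron}, and reflections were lifted to them in \cite{weist-rec}. Theorem \ref{main2} allows us to use all real roots of the cover. Call a positive imaginary root of $\Gamma$ \emph{liftable} if it is the image of two positive real roots of $\tilde\Gamma$ that are not translates of each other.

\begin{lemma}\label{lift}
Liftability is invariant under the Weyl group. A liftable root is the dimension vector of at least two non-isomorphic tree modules over every field.
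\end{lemma}

\begin{proof}
The vertices over $i$ are pairwise non-adjacent. The product of their reflections acts on finitely supported vectors, preserves real roots, commutes with translations and lifts $s_i$. A root with positive image is positive. This gives the first claim. The second follows by applying Theorem \ref{main2}(2) to a finite subquiver of $\tilde\Gamma$ and pushing down.
\end{proof}

A \emph{colored tree} is a finite tree whose vertices are colored by $I$ and whose edges are colored compatibly by $\Omega$, with distinct edge colors at each vertex. It embeds in $\tilde\Gamma$, and its characteristic vector is a real root.

\begin{lemma}\label{second}
Let $\tilde\bv$ be a positive real root of $\tilde\Gamma$ with fundamental image $\bv$. Suppose there are vertices $a,a'$ over the same $i\in I$ with $(\tilde\bv,\be_a)=1$ and $(\tilde\bv,\be_{a'})=-1$. Then $\bv$ is liftable. Such vertices exist whenever $\tilde\bv$ comes from a colored tree.
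\end{lemma}

\begin{proof}
The real root $s_as_{a'}\tilde\bv=\tilde\bv-\be_a+\be_{a'}$ also has image $\bv$. A translation taking $\tilde\bv$ to it would preserve the part of the support not lying over $i$. This set is finite and non-empty, so the translation would be trivial, which is absurd.

If $\tilde\bv$ comes from a colored tree $K$, then $(\tilde\bv,\be_a)$ equals $2-\deg a$ for $a\in K$, and is $0$ or $-1$ otherwise. These numbers sum to $2$ over $K$. So for some $i$ their sum over the vertices of $K$ of color $i$ is positive, and $K$ has a leaf $a$ of that color. Their sum over the whole fibre of $i$ is $(\bv,\be_i)\le0$, which provides $a'$.
\end{proof}

\subsection{Proof of Theorem \ref{main3}}
Real roots are covered by Theorem \ref{main2}. By Lemma \ref{lift} it suffices to show that every fundamental $\bv$ is liftable. Restricting to its support, we assume that all $v_i$ are positive. We have
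\begin{equation}\label{fund}
2v_i\le\sum_jn_{ij}v_j\qquad(i\in I).
\end{equation}
In all cases but the last we construct a colored tree with $v_i$ vertices of color $i$, and apply Lemma \ref{second}.

\subsubsection{No simple edges}
Take a maximal colored tree whose vector $\bu$ of color multiplicities satisfies $\bu\le\bv$. Suppose $u_i<v_i$. By maximality, each vertex of any color $j$ has $n_{ij}$ neighbors of color $i$.

We claim that $u_i=0$. Suppose first that $u_j<v_j$ for some neighbor $j$ of $i$. Then the vertices of colors $i$ and $j$ span a finite forest with all degrees at least $2$, and this forest must be empty. Suppose instead that $u_j=v_j$ for all neighbors $j$. By \eqref{fund} and $n_{ij}\ge2$, the number of edges at vertices of color $i$ is
$$
\sum_jn_{ij}v_j\ \ge\ v_i+\sum_{j:\,n_{ij}>0}v_j.
$$
This exceeds the number of their endpoints, which is impossible in a forest. The claim follows.

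By maximality again, $u_j=0$ for all neighbors $j$ of $i$. Connectedness then gives $\bu=0$, which is absurd. Hence $\bu=\bv$.

\subsubsection{Complete quivers}\label{complete}
Number the vertices so that $v_1\ge v_2\ge\cdots$. We use only that the vertex $2$ is adjacent to all the others. Form $v_2$ stars with centers of color $2$. Distribute the vertices of colors $3,4,\dots$ among them as leaves, with at most one of each color in each star.

A \emph{slot} is a vertex of a star together with an arrow joining its color to $1$. By \eqref{fund} there are at least $2v_1$ slots. Fix an arrow $\gamma$ joining $1$ and $2$, and call a slot \emph{free} if its arrow is not $\gamma$. There are at least $2v_1-v_2\ge v_2$ free slots. Order the stars by decreasing number of free slots, so that the first $m$ stars have at least $m$ of them.

For $m=1,\dots,v_2-1$ add a vertex of color $1$. Join it by $\gamma$ to the center of star $m+1$, and also to an unused free slot of the first $m$ stars. This produces a colored tree. At least $2(v_1-v_2+1)$ slots remain, and we attach the other $v_1-v_2+1$ vertices of color $1$ to them as leaves.

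\subsubsection{Three vertices}\label{three}
The remaining case has vertices $a,b,c$ with $n_{ab}=1$, $n_{ac}=0$ and $n_{bc}=m\ge2$. By \eqref{fund},
$$
2v_a\le v_b,\qquad 2v_b\le v_a+mv_c.
$$
If $v_c\ge v_b$, then \S\ref{complete} applies. So assume $k=v_b-v_c>0$.

If $m\ge3$, then $v_b\le\frac23mv_c\le(m-1)v_c$. Join the vertices of color $c$ into a path using $v_c-1$ vertices of color $b$. There is room for $(m-2)v_c+2$ leaves of color $b$, which is enough. Then attach the vertices of color $a$ to distinct vertices of color $b$.

If $m=2$, then $v_a\ge2k$ and $v_b\ge4k$. The cover is a line of vertices colored alternately $b$ and $c$, with a leaf of color $a$ at each vertex of color $b$. Starting at a vertex of color $b$, put along the line the coordinates
$$
(1,1,2,1,1,1)\ \text{ repeated $k$ times},\quad\text{then }(1,1)\ \text{ repeated $v_b-4k$ times}.
$$
Put $1$ on the $k$ leaves next to a coordinate $2$. Put $1$ also on $v_a-k$ of the $v_b-2k$ leaves next to a coordinate $1$, which is possible since $v_a\le v_b/2$. The resulting vector has image $\bv$. Reflecting at the coordinates $2$ turns it into a colored tree, so it is a real root. Lemma \ref{second} applies to the last vertex of the segment and the vertex just before its beginning, both of color $c$. \qed

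\subsection{Supernova quivers}
The quivers of \cite{GLV} have vertices $(1),\dots,(r)$, each joined to the initial vertex $(i;0)$ of each of $k$ paths $(i;0),(i;1),\dots$. These paths are the long legs.

\begin{proposition}\label{supernova}
Let $k\geq2$ and let $\bv$ be fundamental, with $v_{(l)}=1$ for all $l$ and $v_{(1;0)},v_{(2;0)}>0$. Then $\bv$ is liftable. Hence each root in its Weyl orbit has at least two tree modules over every field.
\end{proposition}

\begin{proof}
Suppose a leg has coordinates $(a_0,\dots,a_s)$ and meets $m$ vertices outside it, all with coordinate $1$. Define its \emph{type} to be $(m-a_0,a_0-a_1,\dots,a_s)$. Reflections at the vertices of the leg permute the entries of the type. Since $\bv$ is fundamental, its legs have types $\mu^1,\dots,\mu^k$ that are partitions of $r$, and $\mu^1,\mu^2$ have at least two non-zero parts. If $r=2$, all coordinates of $\bv$ are at most $1$, and we use a spanning tree of the support. Assume $r\ge3$.

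Call any permutation of $(m-1,1,0,\dots,0)$ a \emph{hook} of size $m\geq1$. Each of $\mu^1,\mu^2$ is a sum of at most $\lceil r/2\rceil$ hooks. Indeed, if its largest part is at least $r/2$, use one hook for each unit outside that part. Otherwise pair off units from different parts, leaving at most one. Splitting off hooks of size one, we can reach any larger number of hooks up to $r$.

Write $\mu^1$ as a sum of $\lceil r/2\rceil$ hooks and $\mu^2$ as a sum of $\lfloor r/2\rfloor+1$ hooks. There are $r+1$ hooks in all, so there is a bipartite tree with $r$ edges whose degrees on the two sides are their sizes. Color the two sides $(1;0)$ and $(2;0)$, and subdivide the edges by the vertices $(1),\dots,(r)$. For $i\ge3$, write $\mu^i$ as a sum of $r$ hooks of size one, and attach a leaf of color $(i;0)$ to each $(l)$.

This colored tree meets one copy of a leg in $\tilde\Gamma$ for each hook. The type of that copy is $(m-1,1,0,\dots)$, where $m$ is the size of the hook. Reflections within each copy turn its type into the prescribed hook. We obtain a real root with image $\bv$.

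Adjacency to the vertices over $(1;0)$ partitions $\{1,\dots,r\}$ into $\lceil r/2\rceil$ blocks, and translations preserve this partition. Since $1<\lceil r/2\rceil<r$, another labelling of the edges changes it. This gives a second lift that is not a translate of the first.
\end{proof}

\section{Examples}

\subsection{Four subspaces}
For the four subspace quiver, $\bv=(3;2,2,1,1)$ is a real root that is not a Schur root. In Theorem \ref{main2}(1) one can take $\bu_1=\bu_3=(1;1,1,0,0)$ and $\bu_2=(1;0,0,1,1)$. The integral form consists of the sublattices
$$
\langle f_1,f_3\rangle,\quad\langle f_1,f_2+f_3\rangle,\quad\langle f_2\rangle,\quad\langle f_1+f_2\rangle
$$
of $\Z^3=\langle f_1,f_2,f_3\rangle$. Its coefficient graph is a tree with nine vertices. Over every field, its endomorphism algebra is spanned by the identity and the map that sends $f_3$ to $f_1$ and kills $f_1,f_2$.

\subsection{A root that needs a thick lift}
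In \S\ref{three} take $m=2$ and $(v_a,v_b,v_c)=(4,8,6)$. No colored tree has these multiplicities, because in a colored tree the numbers of vertices of colors $b$ and $c$ differ by at most one. The construction gives a real root of the cover with two coordinates equal to $2$. Theorem \ref{main2} then supplies tree modules for the whole Weyl orbit of $(4,8,6)$, in every orientation.

\end{document}
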